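\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\theoremstyle{plain}
\newtheorem{theor}{Theorem}[section]
\newtheorem{claim}[theor]{Claim}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{rem}[theor]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\p}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\Mc}{\mathcal M_{n,d}}
\newcommand{\Nb}{\mathcal N}
\newcommand{\Id}{{\rm Id}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\cork}{corank}

\title{The smallest singular value of a $d$-regular random square matrix under all shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
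\maketitle

\begin{abstract}
Let $M$ be the adjacency matrix of a uniformly random $d$-regular directed graph on $n$
vertices, where $d$ is fixed and larger than an absolute constant, and let $K=(\log d)^9$.
We prove that, with probability tending to one,
$s_n(M-z\,\Id)\ge n^{-K}\dist(z,\spec M)$ for all complex $z$ simultaneously.
On the same event $M$ is diagonalizable, its eigenvalues are at distance at least $n^{-K}$
from one another, and the coordinates of every non-constant unit eigenvector are at distance
at least $n^{-K}$ from one another and from zero.
\end{abstract}

\noindent{\small{\bf AMS 2010 Classification:} primary: 60B20, 15B52, 05C80; secondary: 15A12, 60C05}

\tableofcontents

\section{Introduction}

This paper concerns quantitative invertibility of sparse random matrices with dependent
entries. For an $n\times n$ matrix $A$ with singular values $s_1(A)\ge\dots\ge s_n(A)$,
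consider the function $z\mapsto s_n(A-z\,\Id)$. Its zero set is the spectrum of $A$, and its
sublevel sets are the pseudospectra. It never exceeds $\dist(z,\spec A)$, and equality holds for
normal matrices. For a non-normal matrix it can be exponentially smaller, as a Jordan block shows.

Lower bounds for this function are of two kinds. A bound for one fixed $z$ is what the
Hermitization technique needs in order to identify the limiting distribution of the eigenvalues
(see \cite{BC}). A bound by a multiple of $\dist(z,\spec A)$, valid for all $z$ at once, says much more.
It forces $A$ to be diagonalizable, and it controls the sensitivity of every eigenvalue
to perturbations and the norms of all powers of $A$. Polynomial bounds of the second kind,
together with bounds on eigenvalue gaps, were obtained for matrices with independent continuous noise by Banks,
Garza-Vargas, Kulkarni and Srivastava \cite{BGKS1,BGKS2} and by Jain, Sah and Sawhney \cite{JSS},
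and for sparse continuous noise by Shah, Srivastava and Zeng \cite{SSZ}. For discrete entries, simplicity
of the spectrum was proved by Tao and Vu \cite{TV} in the symmetric case, and by Ge \cite{Ge} and by Luh and
O'Rourke \cite{LO} for i.i.d.\ matrices; see \cite{LV,LL} for sparse symmetric matrices.
In all these models the entries are independent (up to symmetry), and the number of random non-zero entries in a row
grows with $n$.

We study a model which has neither property. Let $\Mc$ be the set of $n\times n$ matrices with $0/1$
entries and exactly $d$ ones in each row and each column, and let $M$ be uniformly distributed on $\Mc$.
Thus $M$ is the adjacency matrix of a random $d$-regular digraph, with loops allowed.
Following work of Cook \cite{Cook1,Cook2}, Litvak, Lytova, Tikhomirov, Tomczak-Jaegermann and Youssef \cite{LLTTY} proved that
for $C<d<cn/(\log n\log\log n)$ and every fixed $|z|\le d/6$,
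\begin{equation}\label{old}
 \p\{s_n(M-z\,\Id)\ge n^{-6}\}\ge 1-C\log^2d/\sqrt d .
\end{equation}
They used this to prove the circular law for $d\to\infty$ \cite{LLTTY-c}. They also showed that, for large fixed $d$, a
non-constant eigenvector takes each value at most $Cn\log^2d/\log n$ times \cite{LLTTY-str}.
For fixed $d\ge3$, Huang \cite{Huang} and M\'esz\'aros \cite{Mes} proved that $M$ is non-singular with probability $1-o(1)$.
Recently He and Huang \cite{HH} established the oriented Kesten--McKay law for every fixed $d\ge2$.
They showed that for a fixed Gaussian rational $z\ne0,d$, with probability $1-o(1)$ one has
$s_n(M-z\,\Id)\ge e^{-cn}$ for any given $c>0$, and that the number of singular values below a suitable negative power of $n$ is bounded in probability.

These singular value estimates concern a shift chosen in advance, and they give no information at the
eigenvalues of $M$. To our knowledge, it was not known for any fixed $d\ge3$ whether $M$ is typically
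diagonalizable, whether its spectrum is simple, or whether its eigenvectors can vanish at a vertex.
We answer these questions for all large $d$.

\begin{theor}\label{main}
There is an absolute constant $d_0$ with the following property. Fix $d\ge d_0$ and let $K=(\log d)^9$.
With probability tending to one as $n\to\infty$, a matrix $M$ uniformly distributed on $\Mc$ satisfies the following.
\begin{itemize}
\item[{\rm (i)}] $M$ has $n$ distinct eigenvalues, and any two of them are at distance at least $n^{-K}$.
\item[{\rm (ii)}] The matrix $V$ of unit eigenvectors of $M$ satisfies $\|V\|\,\|V^{-1}\|\le n^K$. Consequently,
\[
 \forall z\in\C\qquad s_n(M-z\,\Id)\ge n^{-K}\dist(z,\spec M).
\]
\item[{\rm (iii)}] Every unit eigenvector $v$ with eigenvalue different from $d$ satisfies
$|v_i|\ge n^{-K}$ and $|v_i-v_j|\ge n^{-K}$ for all $i\ne j$.
\end{itemize}
\end{theor}

Part (ii) determines $s_n(M-z\,\Id)$ in the whole plane up to a polynomial factor. Part (iii) reduces the
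bound of \cite{LLTTY-str} on the size of level sets to one. Applied to $M^T$ and combined with (i), it shows that every
coordinate vector is cyclic for $M$, so the digraph is controllable from each of its vertices.

Regularity is essential here. A matrix with independent Bernoulli entries of mean $d/n$ has linearly many
nilpotent Jordan blocks, coming from isolated edges, and all three assertions fail for it.
We expect Theorem~\ref{main} to hold for all $d\ge3$ with an absolute exponent. Our proof needs $d$ to be large
and fixed, and it gives no rate for the probability in the uniform model.

\smallskip
We now describe the proof. By contiguity, $M$ may be replaced by the sum $A$ of a fixed expander and $\lfloor d/100\rfloor$
random permutation matrices. The main step is a small ball estimate (Theorem~\ref{ball}). If $k\le3$
coordinates of a vector $v$ are prescribed, then the equation $(A-z\,\Id)v=0$ can be solved up to a polynomially small error
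$\delta$ with probability at most about $\delta^k$ for real $z$, and $\delta^{2k}$ away from the real axis.
For $k=2$ this is strong enough for a union bound over all $z$. For $k=1$ it bounds the size of the pseudospectrum,
and hence the condition numbers of the eigenvalues. This last deduction, with its separate treatment of the real axis,
follows the scheme of \cite{BGKS1,BGKS2,JSS}, carried out here at a polynomial scale rather than in a limit.

The usual reduction to the distance from a row to the span of the other rows cannot give such an estimate.
Once all but boundedly many rows are known, only boundedly many matrices remain. We therefore use the randomness of all rows together.
We solve $n-k$ of the equations and show that the law of the $k$ remaining residuals has almost no high frequencies.
Its Fourier transform is the expectation of
\[
 \det(B^*B+\delta^2\Id)\iint e^{\ii\re\langle (A-z\Id)v,\,w\rangle-\delta(\|v\|_2^2+\|w\|_2^2)/2}\,dv\,dw,
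\]
where $B$ is a submatrix of $A-z\,\Id$. Such representations are familiar from the supersymmetry method \cite{Ef}.
The point is that the determinant is a polynomial of low degree in the permutations, so it costs only an
exponential factor.

The pairs $(v,w)$ are then split into three classes.
For {\it non-resonant} pairs, averaging over the permutations gains much more than the determinant costs.
{\it Resonant} pairs lie near dual lattices, and a gain in the spirit of Hal\'asz \cite{Hal} makes their total contribution small.
In both cases we integrate over all vectors instead of classifying them, as in the first moment computations over finite fields \cite{Huang,Mes}
and in inversion of randomness \cite{Tik}. The integrals are controlled by an estimate for the corank of an integer matrix.
Finally, {\it flat} pairs are those for which the random part of the phase is almost trivial.
They contribute nothing unless $A$ has an approximate eigenvector with an almost constant real part.
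We exclude such vectors by adapting the analysis of steep vectors from \cite{LLTTY}.

\section{Preliminaries}

The letters $c,C$ denote positive absolute constants, and $C_d$ denotes a constant depending on $d$. Throughout, $d$ is
larger than an absolute constant and $n$ is sufficiently large in terms of $d$. We set
\begin{gather*}
 L=\log d,\qquad K=L^9,\qquad s=\lfloor d/100\rfloor,\qquad r=2\lceil 500K\rceil,\\
 \eps=L^{-2},\qquad \vartheta=L^{-3/2},\qquad \kappa=d^{-0.49},\qquad \rho=d^{-0.005},\qquad c_0=10^{-3}.
\end{gather*}
We identify $\C$ with $\R^2$ and write $a\cdot b=\re(\bar ab)$. We often write $A-z$ for $A-z\,\Id$.
The submatrix of $W$ with rows $I$ and columns $J$ is $W[I,J]$. For $x\in\R^n$, $(x_i^*)$ is the non-increasing
rearrangement of $(|x_i|)$.

We use two known results. The first is due to Janson \cite{Jan} and to Molloy, Robalewska, Robinson and Wormald \cite{MRRW}.

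\begin{theor}\label{contig}
Fix $d\ge3$, and let $M'$ be a sum of $d$ independent uniform permutation matrices. If $\mathcal F_n\subset\Mc$ and
$\p\{M'\in\mathcal F_n\}\to0$, then $|\mathcal F_n|/|\Mc|\to0$.
\end{theor}

The second is a weak form of a theorem of Coste \cite{Cos}. That theorem is stated for the configuration model, which
produces a uniform element of $\Mc$ after conditioning on an event of probability bounded away from zero.

\begin{theor}\label{coste}
Fix $d\ge3$. With probability $1-o(1)$, the eigenvalue $d$ of $M$ is algebraically simple and all other
eigenvalues have modulus at most $2\sqrt d$.
\end{theor}

For a set $T$ of columns of a non-negative matrix, let $\Nb(T)$ be the set of rows having a non-zero entry in $T$.
We call $W$ an {\it expander} if, for both $W$ and $W^T$, one has $|\Nb(T)|\ge0.9d|T|$ whenever $|T|\le c_0n/d$.

\begin{lemma}\label{expand}
A sum of $d-s$ independent uniform permutation matrices is an expander with probability $1-o(1)$.
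\end{lemma}
\begin{proof}
Let $|T|=k$ and $x=dk/n\le c_0$. Reveal the $(d-s)k\ge0.99dk$ ones in the columns $T$ one at a time.
Each falls in a previously met row with conditional probability at most $2x$. This happens $0.09dk$ or more times with probability
at most $(61x)^{0.09dk}$. There are at most $(ed/x)^k$ sets $T$, and the product of the two bounds is at most $x^k$.
Finally, $\sum_{k\le c_0n/d}(dk/n)^k\to0$.
\end{proof}

{\it From now on $M_0\in\mathcal M_{n,d-s}$ is a fixed expander, $P_1,\dots,P_s$ are independent uniform permutation matrices, and}
\[
 A=M_0+P_1+\dots+P_s .
\]
Every realization of $A$ is an expander with row and column sums $d$. We will use the following count.
Suppose that a non-negative integer matrix has column sums $\Delta$, and view each column as consisting of $\Delta$ units. Then
\begin{equation}\label{alone}
 \begin{array}{c}\text{if $|\Nb(T)|\ge(1-\beta)\Delta|T|$, then at most $2\beta\Delta|T|$ of the units in the}\\
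 \text{columns $T$ share their row with another such unit.}\end{array}
\end{equation}

The next claim follows from Cramer's rule, applied to a basis of the span which has maximal volume.

\begin{claim}\label{cramer}
From a list of at least $m$ vectors in $\R^m$ or $\C^m$ one can choose $m$ vectors such that every member of the list is
their linear combination with coefficients of modulus at most one.
\end{claim}

\begin{lemma}\label{gauss}
Let $Y$ be a real symmetric $m\times m$ matrix, $D$ a positive diagonal matrix, $G=D+YD^{-1}Y$ and $\xi\in\R^m$. Then
\[
 \Big|\int_{\R^m}e^{\frac\ii2y^TYy+\ii\xi^Ty-\frac12y^TDy}\,dy\Big|=(2\pi)^{m/2}\,|\det(D-\ii Y)|^{-1/2}\,e^{-\frac12\xi^TG^{-1}\xi}.
\]
Moreover, $\partial\log|\det(D-\ii Y)|/\partial D_{xx}\ge1/G_{xx}>0$ for each index $x$.
If $Y$ has integer entries and $D\ge\eta\,\Id$ with $\eta>0$, then $|\det(D-\ii Y)|\ge\eta^{\cork Y}$.
\end{lemma}
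\begin{proof}
The real part of $(D-\ii Y)^{-1}$ is $G^{-1}$. This gives the formula, and it shows that the derivative equals
$(G^{-1})_{xx}\ge1/G_{xx}$. By monotonicity it remains to consider $D=\eta\,\Id$. In this case we use that the product of the non-zero eigenvalues of $Y$ is a non-zero integer.
\end{proof}

The last lemma of this section allows us to work at the scale $n^{-K}$ with only $r$ random entries in each row.

\begin{lemma}\label{corank}
Let $Z=\sum_{a=1}^r(-1)^aP_a$. Then $\E\,n^{(r/40)\cork Z}\le5^n$.
\end{lemma}
\begin{proof}
Coranks below $n^{0.9}$ contribute at most $2^n$. So it is enough to prove that
$\p\{\cork Z=j\}\le4^nn^{-rj/36}$ for $j\ge n^{0.9}$.

For a subspace $\mathcal K\subset\R^n$, let $\xi_x\in\mathcal K^*$ be the coordinate functionals, and let the support of $\mathcal K$ be $\{x:\xi_x\neq0\}$.
Call $\mathcal K$ {\it spread} if the span of any $\sqrt n$ or fewer of the functionals contains $\xi_x$ for at most $n^{3/4}$
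indices $x$ of the support. If $\mathcal K$ is not spread, pass to the subspace on which the offending functionals vanish.
The dimension drops by at most $\sqrt n$, and the support loses more than $n^{3/4}$ elements.
Starting from $\ker Z$, we reach a spread subspace $\mathcal K$ of dimension at least $j-n^{3/4}\ge j/2$.
If $S$ is its support, then $\mathcal K=\ker Z\cap\R^S$. Hence $\mathcal K=\ker Z[R,S]$ for a set $R$ of at most $|S|-j/2$ rows.

Fix $R$ and $S$, in one of at most $4^n$ ways. Let $\pi_a$ be the permutation given by $P_a$.
Reveal $\pi_a(i)$ for $i\in R$ and all $a$. This determines $\mathcal K$, and we may assume that it is spread with support $S$.
Reveal also the pairs $(i,a)$ with $i\notin R$ and $\pi_a(i)\in S$. There are at least $j/2$ of them for each $a$.
Now reveal the values $\pi_a(i)$ of these pairs, row by row. Call a pair {\it active} if at least $n^{7/8}$ columns of $S$ are still unused
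by $\pi_a$ when its turn comes. There are at least $rj/4$ active pairs. Each row must satisfy
$\sum_{a:\,\pi_a(i)\in S}(-1)^a\xi_{\pi_a(i)}=0$. It suffices to show that a row with $k$ active pairs does so with conditional probability at most $n^{-k/9}$.

Condition on the inactive values in the row. The other terms $\zeta_1,\dots,\zeta_k$ are independent, and each lies in a given span of at most
$\sqrt n$ functionals with probability at most $n^{-1/8}$. Put $m=\lfloor\sqrt n/r\rfloor$. For $l=1,\dots,k$ in turn, draw a list of $m$ independent copies
of $\zeta_l$. Call a copy {\it stale} if it lies in the span of all copies drawn before it, and let $b_l$ be the number of stale copies in list $l$.
Choosing a uniform element from each list reproduces the law of $(\zeta_l)$.
The copies in list $l$ which are not stale are distinct modulo the span of the earlier lists.
Going from $l=k$ down to $l=1$, we see that at most $\prod_l(1+b_l)$ choices have a prescribed sum.
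The conditional mean of $b_l$, given the earlier lists, is at most $mn^{-1/8}$. The probability is therefore at most $(1/m+n^{-1/8})^k\le n^{-k/9}$.
\end{proof}

\section{Almost constant vectors}

In this section we show that the real part of an approximate eigenvector cannot be almost constant.
This real part is annihilated only by a quadratic polynomial in $A$, so the argument of \cite{LLTTY} has to be carried out for paths of length two.

\begin{theor}\label{const}
There is an event $\Omega$ with $\p(\Omega^c)\le e^{-cn}$ on which the following holds for $A$ and for $A^T$.
Let $|z|\le3\sqrt d$, $v\in\C^n$ and $\tau>0$. Assume that $|((A-z)v)_i|\le\tau$ for all but at most three indices $i$,
and that all but at most $\eps n$ coordinates of $\re v$ are within $\tau$ of one number. Then
\[
 \|\re v\|_\infty+|\im z|\,\|\im v\|_\infty\le n^{CL}\tau .
\]
\end{theor}

\subsection{Individual probability bounds}

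\begin{lemma}\label{individ}
There is an absolute constant $c_1>0$ with the following property. Let $T$ be a set of at most $n/4$ columns, and condition on the columns of
$P_1,\dots,P_s$ indexed by $T$. Fix $y,g\in\R^n$ and $t>0$. Assume that there are sets $J_1,J_2\subset T^c$ of cardinality at least $10^{-4}n/d$ such that
$|y_j-y_{j'}|\ge t$ for all $j\in J_1$ and $j'\in J_2$. Then with probability at least $1-e^{-c_1n}$, at least $c_1n$ indices $i$ satisfy
$|(Ay)_i-g_i|\ge t/2$.
\end{lemma}
\begin{proof}
Form at least $10^{-4}n/d$ disjoint pairs $(j,j')\in J_1\times J_2$. A {\it slot} is such a pair together with an index $a\le s$. Fix $m=\lfloor10^{-7}n\rfloor$ slots.
For each slot, reveal the two rows in which $P_a$ has its ones in the columns $j,j'$. Each of these $2m$ rows repeats an earlier one with
conditional probability at most $4m/n$. So there are fewer than $m/4$ repetitions, except with probability $4^m(4m/n)^{m/4}\le e^{-m}$.
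In that case at least $m/2$ slots share no row with another slot.

Condition on everything except the way in which, in each of these slots, the two rows are matched to $j$ and $j'$.
These are independent fair choices. Each of them changes $(Ay)_i$ by at least $t$ in its own two rows and affects no other row.
The number of indices in question thus dominates a binomial variable with parameters $\lceil m/2\rceil$ and $1/2$. Hoeffding's inequality completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{const}}

By symmetry it is enough to consider $A$. Write $z=a+\ii b$, and let $I$ be the set of exceptional indices. Outside $I$,
\begin{equation}\label{reim}
 |(A-a)\re v+b\im v|\le\tau,\qquad |(A-a)(b\im v)-b^2\re v|\le d\tau
\end{equation}
coordinatewise. Put $q(t)=(t-a)^2+b^2$. Then $|(q(A)\re v)_i|\le3d\tau$ outside $I\cup\Nb(I)$, a set of at most $4d$ rows.
Write $\re v=\gamma\mathbf 1+x$, where $|x_i|\le\tau$ for all but at most $\eps n$ indices. Let $D=d^{10}$. We will show that
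\begin{equation}\label{goal}
 \|x\|_\infty\le D^{\log_2n+2}\,\tau
\end{equation}
outside an event of probability $e^{-cn}$ which does not depend on $z,v,\tau$.

This implies the theorem. Indeed, $q(A)\mathbf 1=q(d)\mathbf 1$ and $q(d)\ge1$, so $|\gamma|$ and $\|\re v\|_\infty$ are at most $n^{CL}\tau$.
The first inequality in \eqref{reim} then bounds $b\im v$ outside $I$. For $j\in I$, \eqref{alone} provides a row outside $I$ whose only unit in the
columns $I$ lies in column $j$. The second inequality in \eqref{reim}, applied to this row, bounds $b\im v_j$.

Suppose that \eqref{goal} fails. Then there is a least power of two $k=2^h\le\eps n$ with $x_k^*>Dx_{2k}^*$, and $x_k^*\ge D^2\tau$.
Normalize so that $x_k^*=1$. Let $S\subset T$ be the positions of the $k$ and of the $2k$ largest coordinates in absolute value.
Define $x'$ by replacing the coordinates outside $T$ with zero and rounding the others, away from zero, to multiples of $d^{-5}$.
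Then $q(A)x'$ is within $5d^{-3}$ of a constant outside at most $4d$ rows. Also $\|x'\|_\infty\le n^{CL}$.
Rounding $2a$ and this constant, we obtain numbers $a',\gamma'$ from a fixed set of cardinality $n^{CL}$ such that
\begin{equation}\label{event}
 y:=Ax'-a'x'\quad\text{satisfies}\quad|(Ay)_i-\gamma'|<1/100\quad\text{for all but at most $4d$ indices $i\notin T$.}
\end{equation}

\smallskip\noindent{\it Case 1: $k\le c_0n/(2d^2)$.}
Most rows lie outside $T\cup\Nb(T)\cup\Nb(\Nb(T))$, and $(Ay)_i=0$ there. Hence $|\gamma'|<1/100$.
By expansion, $|\Nb(\Nb(T))|\ge0.81d^2|T|$. By \eqref{alone} applied to $A^2$, at least $0.24d^2k$ rows of $A^2$ contain exactly one unit
in the columns $T$, this unit being in $S$. One of these rows lies outside $T\cup\Nb(T)$ and is not exceptional.
For it $|(Ay)_i|\ge1$, which contradicts \eqref{event}.

\smallskip\noindent{\it Case 2: $k>c_0n/(2d^2)$.}
By minimality of $k$, we have $x^*_{2^l}\le D^{h-l}$ for $l\le h$. Choose the positions of the $2^l$ largest coordinates for each $l\le h+1$, and then their values.
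Since $n/k\le Cd^2$ and $\sum_l2^l(h-l)\le2k$, there are at most $d^{Ck}\le e^{Cn/L}$ possibilities for $(S,T,x',a',\gamma')$.
It is therefore enough to show that for each of them \eqref{event} has probability at most $e^{-cn}$.

We claim that, except with probability $e^{-cn}$, there are sets $J_1,J_2\subset T^c$ as in Lemma~\ref{individ} for the vector $y$ with $t=1/4$.
If $k\le c_0n/(2d)$, then this always holds. Indeed, by \eqref{alone} at least $dk/2\ge c_0n/(4d)$ indices $i\notin T$ have $|y_i|\ge1$, while at least $n/2$ of them have $y_i=0$.
If $k>c_0n/(2d)$, apply Lemma~\ref{individ} without conditioning to $x'$, the sets $S$ and $T^c$, $t=1$, and the constant vectors $g$ with value in
$\frac1{10}\Z\cap[-n^{CL},n^{CL}]$. Except with probability $e^{-cn}$, for every real $\lambda$ at least $c_1n/2$ indices $i\notin T$ then satisfy $|y_i-\lambda|\ge0.4$.
In this case we take for $J_1$ and $J_2$ the positions of the $\lfloor c_1n/5\rfloor$ largest and smallest values of $y$ on $T^c$.

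The vector $y$ depends only on the columns of $A$ indexed by $T$. Condition on these columns of $P_1,\dots,P_s$ and apply Lemma~\ref{individ} again, with $g=\gamma'\mathbf 1$.
Since $c_1n>2k+4d$, the event \eqref{event} has probability at most $e^{-cn}$. \qed

\section{Bounds for non-flat pairs of vectors}\label{s:flat}

Fix $|z|\le3\sqrt d$ and $n^{-K}\le\delta\le1$, a set $I$ of $k\le3$ rows, and a set $J$ of $k$ columns. Put
\[
 N=n-k,\qquad X=A-z,\qquad B=X[I^c,J^c],\qquad f=\det(B^*B+\delta^2\Id).
\]
We regard the rows and the columns as $2n$ distinct {\it vertices}. A {\it pair} $u=(w,v)$ assigns a complex number $w_i$ to each row and a complex number $v_j$ to each column.
The values on the {\it boundary} $\partial=I\cup J$ are fixed and have modulus at most $n^K$.
The vector of the other $2N$ coordinates is $u'\in\R^{4N}$, and $du$ is Lebesgue measure in $u'$. Set
\[
 \Phi(u)=\re\langle Xv,w\rangle,\qquad \Phi_W(u)=\sum_{i,j}W_{ij}\,w_i\cdot v_j\quad\text{for a real matrix }W .
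\]
To rows $i,i'$ and columns $j,j'$ we associate the {\it angle} $(w_i-w_{i'})\cdot(v_j-v_{j'})$. This is the change of $\Phi$ under the corresponding switching, up to sign.
A pair is {\it $\tau$-flat} if, after deleting at most $\eps n$ vertices, all angles are at most $\tau$ in absolute value.
Let $\mathcal U$ be the set of pairs with $\|u\|_\infty\le n^K$ which are not $1600$-flat.

\begin{theor}\label{nonflat}
One has $\E f^{-1}\le C^n$ and
\[
 \int_{\mathcal U}\big|\E\,fe^{\ii\Phi(u)}\big|\,e^{-\delta\|u'\|_2^2/2}\,du\le e^{-n}.
\]
\end{theor}

A pair is {\it resonant} if at most $\rho n^4$ of its $n^4$ angles are at distance more than $\kappa$ from $2\pi\Z$.
Let $\mathcal R$ be the set of resonant pairs in $\mathcal U$.

\subsection{Separating the permutations}

For a uniform permutation matrix $P$ and a function $h$ with $|h|\le1$, put
\[
 \psi_h(u)=\E\,h(P)e^{\ii\Phi_P(u)} .
\]
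We say that $h$ is {\it determined by} a set $R$ of vertices if it depends only on the positions of the ones of $P$ in the rows and columns belonging to $R$.

\begin{lemma}\label{laplace}
Let $Q\subset[s]$. There is a family of at most $(|Q|+1)^{4n}$ tuples $(h_a)_{a\in Q}$ such that for all $u$,
\[
 \big|\E\,fe^{\ii\Phi(u)}\big|\le(Cd)^n\sum_{(h_a)}\ \prod_{a\in Q}|\psi_{h_a}(u)| .
\]
In each tuple $|h_a|\le1$, and the functions $h_a$ are determined by pairwise disjoint sets of vertices.
\end{lemma}
\begin{proof}
The number $f$ is the determinant of $\left(\begin{smallmatrix}\delta&\ii B\\ \ii B^*&\delta\end{smallmatrix}\right)$.
Write this matrix as $W_0+\sum_{a\in Q}W_a$, where $W_a$ is the contribution of $P_a$. By multilinearity and Laplace expansion,
\[
 f=\sum\pm\det W_0[R_0,S_0]\prod_{a\in Q}\det W_a[R_a,S_a],
\]
where the sum is over pairs of ordered partitions of the index set with $|R_a|=|S_a|$. Take $h_a=\det W_a[R_a,S_a]$. It has modulus $0$ or $1$ and is determined by $R_a$.
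By independence, it remains to bound $\E|\det W_0[R_0,S_0]|$.

By Hadamard's inequality this minor is at most $(1+\|W_0\|_{HS}^2/2N)^N$. Further,
\[
 \|W_0\|_{HS}^2\le Cdn+C\sum_{a\ne a'}\operatorname{tr}(P_a^TP_{a'}).
\]
Each trace is at least $j$ with probability at most $1/j!$. Taking $j=\lceil n/\sqrt{\log n}\,\rceil$ shows that its $L^n$-norm is $o(n)$. So the expectation is at most $(Cd)^n$.
\end{proof}

Let $Z$ be as in Lemma~\ref{corank}. Since $r$ is even, $|\psi_h(u)|^r=\E\,g\,e^{\ii\Phi_Z(u)}$ for a random variable $g$ with $|g|\le1$ which does not depend on $u$.
Hence for every integrable $F\ge0$,
\begin{equation}\label{parseval}
 \int|\psi_h|^rF\,du\le\E\Big|\int e^{\ii\Phi_Z}F\,du\Big| .
\end{equation}
Let $Y$ be the symmetric $2N\times2N$ matrix with zero diagonal blocks and off-diagonal block $Z[I^c,J^c]$.
Then $\|Y\|\le r$ and $\cork Y\le2\cork Z+6$. As $r\ge1000K$, Lemma~\ref{corank} gives
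\begin{equation}\label{corY}
 \E\,n^{10K\cork Y}\le6^n .
\end{equation}
Take $F=e^{-\delta\|u'\|_2^2/2}$ in \eqref{parseval}, and apply Lemma~\ref{gauss} separately to the real and the imaginary parts of $u'$. We obtain
\begin{equation}\label{integr}
 \int|\psi_h|^re^{-\delta\|u'\|_2^2/2}\,du\le(2\pi)^{2N}\,\E\,\delta^{-\cork Y}\le C^n .
\end{equation}

\subsection{Non-resonant pairs}

\begin{lemma}\label{decay}
If $u$ is not resonant and $h$ is determined by at most $\rho n/100$ vertices, then $|\psi_h(u)|\le\exp(-c\rho^2\kappa^2n)$.
\end{lemma}
\begin{proof}
Condition on the ones which determine $h$. The rest of $P$ is a uniform bijection, which we generate as follows.
Order the remaining rows and the remaining columns at random. Match each consecutive couple of rows $i,i'$ to the corresponding couple of columns $j,j'$ in one of the two
possible ways, chosen by a fair coin. Averaging over this coin produces the factor $|\cos(\theta/2)|$, where $\theta$ is the angle of $i,i',j,j'$.
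During the first $\lfloor\rho n/100\rfloor$ steps, at most $3\rho n/100$ rows and as many columns are unavailable.
So at each of these steps $\dist(\theta,2\pi\Z)>\kappa$ with conditional probability at least $\rho/2$, and then $|\cos(\theta/2)|\le1-\kappa^2/10$.
\end{proof}

\subsection{Resonant pairs}

We first cover $\mathcal R$ by neighbourhoods of lattices. A {\it frame} consists of points $v_*,w_*\in\R^2$ of norm at most $2n^K$ and real $2\times2$ matrices $p,q$ with singular values in
$[n^{-2K}/2,\,4n^K]$. It defines coordinates $t_x\in\R^2$ on the vertices by
\[
 v_j=v_*+pt_j,\qquad w_i=w_*+qt_i .
\]
Put $\Gamma=q^Tp$. Let $\Gamma_x=\Gamma$ if $x$ is a column, and $\Gamma_x=\Gamma^T$ if $x$ is a row.

\begin{lemma}\label{cover}
There is a family of at most $n^{CK}$ frames, all with $\|\Gamma\|\ge1$, such that for every $u\in\mathcal R$ there are a frame in the family and a set $H\supset\partial$ of
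at most $9\sqrt\rho\,n$ vertices for which
\begin{equation}\label{near}
 |t_x|\le20\quad\text{and}\quad\dist(\Gamma_xt_x,2\pi\Z^2)\le3\kappa\qquad\text{for all }x\notin H .
\end{equation}
\end{lemma}
\begin{proof}
Let $m=\lceil\rho^{-1/2}\rceil$. Let $p_0,\dots,p_m$ be differences $v_j-v_{j'}$, and let $q_0,\dots,q_m$ be differences $w_i-w_{i'}$, where all indices are independent and uniform.
By Claim~\ref{cramer} and exchangeability, $p_0$ is a combination of two of $p_1,\dots,p_m$ with coefficients in $[-1,1]$, except with probability $2/(m+1)$.
Except with probability $m\rho$, the products $p_0\cdot q_l$, $1\le l\le m$, are all within $\kappa$ of $2\pi\Z$. The same holds with rows and columns interchanged.
We can therefore fix $p_l,q_l$ for $l\ge1$, and the subtracted values $v_*,w_*$ in $p_0,q_0$, so that these properties hold for $p_0=v_j-v_*$ and $q_0=w_i-w_*$ at all but $8\sqrt\rho\,n$ vertices.
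Let $H$ consist of those vertices and $\partial$.

Let the columns of $p$ be two of $p_1,\dots,p_m$ given by Claim~\ref{cramer}, and define $q$ in the same way.
For a column $j\notin H$ we have $v_j-v_*\in p[-2,2]^2$, and both coordinates of $q^T(v_j-v_*)$ are within $\kappa$ of $2\pi\Z$. Rows are analogous.

Put $\tau=n^{-2K}$. Raise the singular values of $p$ which are less than $\tau$ to $\tau$, and round the entries to $(\tau/100)\Z$.
The resulting matrix $\tilde p$ satisfies $\|\tilde p-p\|\le2\tau$ and $\|\tilde p^{-1}\|\le2/\tau$, so $\|\tilde p^{-1}p\|\le5$.
Treat $q$ in the same way, and round $v_*,w_*$ to the same grid. The products above change by $O(n^{-K})$, and the new frame satisfies \eqref{near}.
If $\|\Gamma\|<1$, then all angles outside $H$ are at most $40^2$ in absolute value. Since $|H|\le\eps n$, this contradicts $u\in\mathcal U$.
\end{proof}

\begin{lemma}\label{reson}
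For every $h$ with $|h|\le1$ one has $\int_{\mathcal R}|\psi_h|^r\,du\le d^{-1.4n}$.
\end{lemma}
\begin{proof}
Fix a frame and a set $H$ from Lemma~\ref{cover}. There are at most $C^n$ choices. By Poisson summation,
\[
 \varphi(y):=\sum_{m\in\Z^2}\kappa^2e^{-\kappa^2|m|^2/2}e^{\ii m\cdot y}=2\pi\sum_{l\in\Z^2}e^{-|y-2\pi l|^2/2\kappa^2} .
\]
Put $\eta=n^{-7K}$ and
\[
 F(u)=\prod_{x\notin H}e^{-|t_x|^2/2}\varphi(\Gamma_xt_x)\prod_{x\in H\setminus\partial}e^{-\eta|t_x|^2/2}.
\]
If $\|u\|_\infty\le n^K$, then $|t_x|\le6n^{3K}$ for all $x$. Hence $F\ge c^n$ on the part of $\mathcal R$ where \eqref{near} holds.
By \eqref{parseval}, it is enough to estimate $\int e^{\ii\Phi_Z}F\,du$ for fixed $Z$.

The row and column sums of $Z$ vanish, so $\Phi_Z=\sum_{i,j}Z_{ij}\,t_i^T\Gamma t_j$.
Let $\gamma_1\ge\gamma_2$ be the singular values of $\Gamma$, so that $1\le\gamma_1\le16n^{2K}$. Put $\bar\gamma_l=\min(1,\gamma_l)$.
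Expand each factor $\varphi$ in its Fourier series, with index $m_x$. Pass to the variables $t_x$, written in the singular bases of $\Gamma$. The Jacobian is $(\gamma_1\gamma_2)^N$.
For fixed $(m_x)$ the integral splits into two Gaussian integrals over $\R^{2N}$, one for each $l=1,2$.
By Lemma~\ref{gauss}, the $l$-th of them, multiplied by $\gamma_l^N$, has modulus
\begin{equation}\label{factor}
 (2\pi)^N\,|\det(D/\gamma_l-\ii Y)|^{-1/2}\exp\Big(-\tfrac12\xi^T(D+\gamma_l^2YD^{-1}Y)^{-1}\xi\Big).
\end{equation}
Here $D$ equals $1$ outside $H$ and $\eta$ on $H\setminus\partial$. Let $U$ be the set of vertices outside $H$ which are not joined to $H$ by a non-zero entry of $Z$. Then
$|U|\ge2n-(r+1)|H|\ge1.99n$. The boundary values do not enter $\xi_x$ for $x\in U$. Thus for such $x$ we have $\xi_x=\gamma_l(O_xm_x)_l$, with an orthogonal matrix $O_x$.

For $y$ supported on $U$, we have $y^T(D+\gamma_l^2YD^{-1}Y)y\le(1+r^2\gamma_l^2)\|y\|_2^2$.
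The inequality $\xi^TG^{-1}\xi\ge2\xi^Ty-y^TGy$, valid for positive definite $G$, then shows that the exponential in \eqref{factor} is at most
\[
 \prod_{x\in U}\exp\Big(-\frac{\gamma_l^2\,(O_xm_x)_l^2}{2(1+r^2\gamma_l^2)}\Big).
\]
If $0<G\le2\,\Id$ is a $2\times2$ matrix, then $\sum_{m\in\Z^2}e^{-m^TGm/2}\le C(\det G)^{-1/2}$, again by Poisson summation.
So summation over $m_x$, with the Fourier coefficients of $\varphi$, gives at most $C$ for $x\notin U$, and at most
\begin{equation}\label{gain1}
 C\prod_{l=1,2}\min\big(1,\,2r\kappa/\bar\gamma_l\big)\qquad\text{for each }x\in U.
\end{equation}

We turn to the determinants. Let $\eta'=n^{-10K}$. For $\lambda\ge1$, let $D_\lambda$ equal $\lambda$ outside $H$ and $\eta'$ on $H\setminus\partial$.
For $x\in U$ we have $(D_\lambda+YD_\lambda^{-1}Y)_{xx}\le\lambda+r^2/\lambda$. Integrating the derivative bound of Lemma~\ref{gauss} gives
\[
 |\det(D_\lambda-\ii Y)|\ge\Big(\frac{\lambda^2+r^2}{1+r^2}\Big)^{|U|/2}(\eta')^{\cork Y}.
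\]
If $\gamma_l<1$, then $D/\gamma_l\ge D_{1/\gamma_l}$. If $\gamma_l\ge1$, then $D/\gamma_l\ge\eta'\,\Id$. In both cases
\begin{equation}\label{gain2}
 |\det(D/\gamma_l-\ii Y)|^{-1/2}\le\big((r+1)\bar\gamma_l\big)^{|U|/2}\,n^{5K\cork Y}.
\end{equation}

The quantity $\bar\gamma_l^{1/2}\min(1,2r\kappa/\bar\gamma_l)$ is at most $2r\kappa$ for $l=1$, and at most $(2r\kappa)^{1/2}$ for $l=2$.
Combining \eqref{gain1}, \eqref{gain2} and \eqref{corY}, we get
\[
 \int_{\mathcal R}|\psi_h|^r\,du\le C^n\big(Cr^3\kappa^{3/2}\big)^{1.99n}.
\]
Since $\kappa^{1.5\cdot1.99}\le d^{-1.46}$ and $r\le CL^9$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem~\ref{nonflat}}

With zero boundary values, $f^{-1}=(2\pi)^{-2N}\int e^{\ii\Phi-\delta\|u'\|_2^2/2}\,du$. Since $|\E e^{\ii\Phi}|\le|\psi_1|^r$, the first assertion follows from \eqref{integr}.

On $\mathcal R$ we apply Lemma~\ref{laplace} with $|Q|=r$. By H\"older's inequality and Lemma~\ref{reson}, the integral over $\mathcal R$ is at most
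$(Cd)^n(r+1)^{4n}d^{-1.4n}\le e^{-2n}$.

On $\mathcal U\setminus\mathcal R$ we apply Lemma~\ref{laplace} with $Q=[s]$. In each tuple, all but at most $200/\rho$ of the functions are determined by at most $\rho n/100$ vertices.
We bound $d/200$ of the corresponding factors by Lemma~\ref{decay}, and we integrate $r$ other factors using H\"older's inequality and \eqref{integr}.
The result is at most $d^{Cn}\exp(-c\rho^2\kappa^2dn)=d^{Cn}\exp(-cd^{0.01}n)\le e^{-2n}$. \qed

\section{The small ball estimate and completing the proof of the main theorem}

\begin{theor}\label{ball}
Let $|z|\le3\sqrt d$ and $n^{-K}\le\delta\le n^{-L^4}$. Let $J\subset[n]$ with $1\le k=|J|\le3$, and let $\alpha\in\C^J$ have a coordinate equal to $n^{-1/2}$. Then the event
\[
 \big\{\exists v\in\C^n:\ v_J=\alpha,\ \|v\|_2\le2,\ \|(A-z)v\|_2\le\delta\big\}
\]
has probability at most $\delta^{k-0.01}$. If $|\im z|\ge\delta^{1/L^2}$, then it has probability at most $\delta^{2k-0.01}$.
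\end{theor}

Fix $z,J,\alpha$, and $a\in J$ with $\alpha_a=n^{-1/2}$. We may assume that $\|\alpha\|_2\le2$. For $\delta>0$ put
\[
 E(\delta)=\tfrac12\min\big\{\delta^{-2}\|Xv\|_2^2+\|v\|_2^2:\ v_J=\alpha\big\},\qquad \Pi(\delta)=\E\,e^{-E(\delta)}.
\]
The probability in the theorem is at most $e^{5/2}\,\Pi(\delta)$.

\subsection{The law of the residual}

Given $\delta$ and a set $I$ of $k$ rows, we use the notation of Section~\ref{s:flat}. Consider on $\{v:\,v_J=\alpha\}$ the measure
\[
 (2\pi\delta^2)^{-N}f\,\exp\Big(-\frac{\|(Xv)_{I^c}\|_2^2}{2\delta^2}-\frac{\|v\|_2^2}2\Big)\,dv ,
\]
and let $\mu_I$ be its image under $v\mapsto(Xv)_I$. This is a random measure on $\C^I$.

\begin{lemma}\label{resid}
The mass of $\mu_I$ is at most one, and $\int e^{-|\xi|^2/2\delta'^2}d\mu_I(\xi)\le e^{-E(\delta')}$ for $\delta'\ge\delta$.
For every realization of $A$ there is $I$ such that
\[
 \int e^{-|\xi|^2/2\delta^2}d\mu_I(\xi)\ge(4n)^{-3}e^{-E(\delta)} .
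\]
\end{lemma}
\begin{proof}
The integral of $e^{-Q}$, for a quadratic polynomial $Q$ with positive definite Hessian, equals $e^{-\min Q}$ times the integral for its homogeneous quadratic part.
The factor $(2\pi\delta^2)^{-N}f$ normalizes the latter integral in the definition of $\mu_I$. This proves the upper bounds.
By Claim~\ref{cramer} we can choose $I$ with $X[I,J^c]=GB$, where the entries of $G$ have modulus at most one. The last integral is then equal to
$e^{-E(\delta)}/\det\big(\Id+GB(B^*B+\delta^2)^{-1}B^*G^*\big)$, and this determinant is at most $(1+3n)^3$.
\end{proof}

For $\Theta\in\C^I$, put $\widehat\mu_I(\Theta)=\int e^{\ii\re\langle\xi,\Theta\rangle}d\mu_I(\xi)$.

\begin{prop}\label{fourier}
Let $n^{-K}\le\delta\le n^{-L^3}$. If $\|\Theta\|_2\le n/\delta$ and
\[
 \|\re\Theta\|_\infty+|\im z|\,\|\im\Theta\|_\infty\ge\delta^{\vartheta-1},
\]
then $|\E\,\widehat\mu_I(\Theta)|\le e^{-cn}$.
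\end{prop}
\begin{proof}
Write $\exp(-\|(Xv)_{I^c}\|_2^2/2\delta^2)$ as a Fourier integral in a variable $w_{I^c}$, and rescale $v$ and $w$ by reciprocal factors. This gives
\[
 \widehat\mu_I(\Theta)=e^{-\|\alpha\|_2^2/2}\,(2\pi)^{-2N}f\int e^{\ii\Phi(u)}e^{-\delta\|u'\|_2^2/2}\,du,
\]
with boundary values $v_J=\alpha/\sqrt\delta$ and $w_I=\sqrt\delta\,\Theta$. Set
\[
 \theta=\delta^{4\vartheta},\qquad\sigma^2=\theta/\delta,\qquad\ell=2n/\sqrt\delta,\qquad\tau=20\sigma n\ell .
\]
Let $g_\sigma$ be the centered Gaussian density on $\R^{4N}$ with covariance $\sigma^2\Id$. Then
\[
 e^{-\delta\|u'\|_2^2/2}=\int g_\sigma(u'-\tilde u')\,W(\tilde u)\,d\tilde u,\qquad
 W(\tilde u)=(1-\theta)^{-2N}e^{-\delta\|\tilde u'\|_2^2/2(1-\theta)} .
\]
Here $\tilde u$ has the same boundary values as $u$. Since $\theta\le1/n$, we have $W(\tilde u)\le Ce^{-\delta\|\tilde u'\|_2^2/2}$.
Let $\mathcal Z$ be the set of $\tau$-flat pairs with $\|\tilde u\|_\infty\le2\ell$. Split the last integral as $\chi_1(u)+\chi_2(u)$, where $\chi_1$ is the integral over $\mathcal Z$.
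These two functions are not random.

\smallskip\noindent{\it The contribution of $\chi_2$.}
If $u$ is $1600$-flat, $\|u\|_\infty\le\ell$ and $\|u-\tilde u\|_\infty\le\sigma n$, then $\tilde u\in\mathcal Z$. For such $u$ we therefore have $\chi_2(u)\le Cne^{-n^2/2}$.
Also $\chi_2(u)\le e^{-\delta\|u'\|_2^2/2}$ for all $u$, which handles $\|u\|_\infty>\ell$. It follows that $\chi_2(u)\le e^{-n^2/8}e^{-\delta\|u'\|_2^2/4}$ outside $\mathcal U$.
As $f\le(5d^2)^n$, the pairs outside $\mathcal U$ contribute at most $e^{-n}$. By Theorem~\ref{nonflat}, so do the pairs in $\mathcal U$, after taking expectation.

\smallskip\noindent{\it The contribution of $\chi_1$ on the event $\Omega$.}
Let $\mathcal H$ be the Hessian of $\Phi$ in $u'$. Its eigenvalues are $\pm s_j(B)$, each taken twice. By Lemma~\ref{gauss}, the integral
$\mathcal I(\tilde u)=\int g_\sigma(u'-\tilde u')e^{\ii\Phi(u)}du$ satisfies
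\begin{equation}\label{packet}
 |\mathcal I(\tilde u)|=\det(\Id+\sigma^4\mathcal H^2)^{-1/4}
 \exp\Big(-\frac{\sigma^2}2\big\langle(\Id+\sigma^4\mathcal H^2)^{-1}\nabla\Phi(\tilde u),\nabla\Phi(\tilde u)\big\rangle\Big).
\end{equation}
We claim that on the event $\Omega$ of Theorem~\ref{const} one has $\|\nabla\Phi(\tilde u)\|_2\ge\sigma n$ for every $\tilde u=(w,v)\in\mathcal Z$.

Suppose not. Then $|(Xv)_i|\le\sigma n$ for $i\notin I$, and $|(X^*w)_j|\le\sigma n$ for $j\notin J$. Let $H$ be the set deleted in the definition of flatness, and let $i,i'\notin H$ be rows.
The vector $\overline{(w_i-w_{i'})}\,v$ satisfies the assumptions of Theorem~\ref{const} with tolerance $\tau$. Its coordinate $a$ gives $|(w_i-w_{i'})\cdot v_a|\le n^{CL}\tau$.
Hence $v_aw$ satisfies the assumptions of the same theorem for $A^T$ and $\bar z$, with tolerance $n^{CL}\tau$. (Recall that $v_a$ is real.)
Since $v_aw_I=\Theta/\sqrt n$, we conclude that
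\[
 \|\re\Theta\|_\infty+|\im z|\,\|\im\Theta\|_\infty\le n^{CL}\tau=40\,n^{CL+2}\delta^{2\vartheta-1}.
\]
This contradicts the assumption on $\Theta$, because $\delta^\vartheta\le n^{-L^{3/2}}$.

As $\|\mathcal H\|\le2d$, the claim gives $|\mathcal I|\le e^{-n^2/10d^2}$ on $\mathcal Z$. So on $\Omega$ the contribution of $\chi_1$ is at most $e^{-n}$.

\smallskip\noindent{\it The contribution of $\chi_1$ on $\Omega^c$.}
For any $A$, it is at most $\Lambda:=(2\pi)^{-2N}f\int|\mathcal I|\,W\,d\tilde u$, the integral being over all $\tilde u$.
By \eqref{packet} this is a Gaussian integral, and dropping the boundary terms can only increase it. With $y_j=\sigma^2s_j(B)$ we get
\[
 \Lambda\le C\prod_{j}\frac{(y_j^2+\theta^2)(1+y_j^2)}{(\theta+y_j^2)^2}
 =C\prod_j\Big(1+\frac{(1-\theta)^2y_j^2}{(\theta+y_j^2)^2}\Big)\le Ce\,(2/\theta)^{m},
\]
where $m$ is the number of singular values of $B$ not exceeding $\eta:=\sqrt n/\sigma^2$. Note that $\delta\le\eta\le\sqrt\delta$, so $2/\theta\le\eta^{-10\vartheta}$.
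The first assertion of Theorem~\ref{nonflat}, with $\eta$ in place of $\delta$, gives $\E\,\eta^{-2m}\le(Cd^2)^n$. By Jensen's inequality,
\[
 \E\Lambda^2\le C(Cd^2)^{10\vartheta n}\le\exp(Cn/\sqrt L).
\]
Since $\p(\Omega^c)\le e^{-cn}$ with an absolute constant $c$, and $L$ is large, the Cauchy--Schwarz inequality yields $\E\Lambda\mathbf 1_{\Omega^c}\le e^{-cn/4}$.
\end{proof}

\subsection{Proof of Theorem~\ref{ball}}

We first compare two nearby scales. Let $n^{-K}\le\delta\le n^{-L^3}$, and set
\[
 T=\delta^{\vartheta-1},\qquad T'=\max\big(T,\ \min(T/|\im z|,\,n/\delta)\big),\qquad\delta^+=2n/T,
\]
with $T/0=\infty$. Fix $I$, and let $\nu$ be the density of the convolution of $\E\mu_I$ with the centered Gaussian measure on $\C^I=\R^{2k}$ of covariance $\delta^2\Id$. Then
\[
 \E\int e^{-|\xi|^2/2\delta^2}d\mu_I=(2\pi\delta^2)^k\nu(0).
\]
Let $\mathcal Q$ be the box $\{\|\re\Theta\|_\infty\le T,\ \|\im\Theta\|_\infty\le T'\}$. By Proposition~\ref{fourier}, and by Gaussian decay for $\|\Theta\|_2>n/\delta$,
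the integral of $|\widehat\nu|$ outside $\mathcal Q$ is at most $e^{-cn}$.

Let $\phi$ be the convolution of the indicator of $2\mathcal Q$ with the centered Gaussian density of covariance $(T/n)^2\Id$.
Then $0\le\phi\le1$, and $1-\phi\le Ce^{-n^2/2}$ on $\mathcal Q$. The inverse Fourier transform of $\phi$ is bounded in modulus by $C(TT')^ke^{-T^2|\xi|^2/2n^2}$.
Fourier inversion and Lemma~\ref{resid} give
\[
 \nu(0)\le C(TT')^k\int e^{-T^2|\xi|^2/2n^2}\nu(\xi)\,d\xi+e^{-cn}\le C(TT')^k\,\Pi(\delta^+)+e^{-cn}.
\]
Sum over $I$ and use the lower bound in Lemma~\ref{resid}. We have $\delta T=2n\delta/\delta^+$, and $\delta T'$ is at most both $n$ and $\delta T\max(1,|\im z|^{-1})$. Therefore
\begin{align}
 \Pi(\delta)&\le n^{20}(\delta/\delta^+)^k\,\Pi(\delta^+)+e^{-cn},\label{step1}\\
 \Pi(\delta)&\le n^{20}\max(1,|\im z|^{-3})\,(\delta/\delta^+)^{2k}\,\Pi(\delta^+)+e^{-cn}.\label{step2}
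\end{align}

Now let $\delta$ be as in the theorem. Let $k'=k$ for its first assertion and $k'=2k$ for the second.
Put $\delta_0=\delta$ and $\delta_{j+1}=\delta_j^+$, and stop as soon as $\delta_j>\delta^{0.001}$.
Before this moment $\delta_j\le n^{-L^3}$ and $\delta_{j+1}/\delta_j\ge\delta^{-\vartheta/1000}$. In particular, the number of steps is at most $1000/\vartheta$.
The prefactor in \eqref{step1} or \eqref{step2} is at most $\delta^{-20/L^4-3/L^2}$, which is at most $(\delta_{j+1}/\delta_j)^{0.001}$ for large $d$. Hence
\[
 \Pi(\delta_j)\le(\delta_j/\delta_{j+1})^{k'-0.001}\,\Pi(\delta_{j+1})+e^{-cn}.
\]
Since $\Pi\le1$, we obtain $\Pi(\delta)\le\delta^{0.999(k'-0.001)}+C_de^{-cn}$. As $k'\le6$, this is at most $e^{-5/2}\delta^{k'-0.01}$. \qed

\subsection{Proof of the main theorem}

We first work with $A$, and in Steps 1--3 we consider only eigenvalues in the disc $|\lambda|\le2\sqrt d$. Put
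\[
 \delta_1=n^{-2L^4},\qquad\delta_2=\delta_1^{2L^2},\qquad R_1=\delta_2^{10},\qquad R_2=R_1^{L^2}=n^{-40L^8}.
\]
All scales used below lie in the range of Theorem~\ref{ball}. Any unit vector can be multiplied by a scalar of modulus at most one so that
one of its largest coordinates, say $v_a$, equals $n^{-1/2}$. We call this {\it normalization}.
In particular, the case $k=1$ of Theorem~\ref{ball} gives
\begin{equation}\label{wegner}
 \p\{s_n(A-z)\le\delta\}\le n\delta^{0.99},\quad\text{and}\quad\p\{s_n(A-z)\le\delta\}\le n\delta^{1.99}\ \text{ if }\ |\im z|\ge\delta^{1/L^2}.
\end{equation}

\smallskip\noindent{\it Step 1: vectors with a zero coordinate.}
Suppose that $|z|\le2\sqrt d$ and that a unit vector $v$ satisfies $v_b=0$ and $\|(A-z)v\|_2\le\delta_2$.
Normalize $v$, and take $J=\{a,b\}$ and $\alpha=(n^{-1/2},0)$.
If $|\im z|\le\delta_1$, replace $z$ by the nearest point of $\delta_1\Z$. Otherwise replace it by the nearest point of $\delta_2\Z[\ii]$.
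By Theorem~\ref{ball} and the union bound, such $z$ and $v$ exist with probability at most
\[
 C_d\,n^2\big(\delta_1^{-1}(3\delta_1)^{1.99}+\delta_2^{-2}(2\delta_2)^{3.99}\big)\le n^{-2}.
\]
We discard this event. Every two-dimensional subspace contains a unit vector with a zero coordinate, so
\begin{equation}\label{second}
 s_{n-1}(A-z)\ge\delta_2\qquad\text{for all }|z|\le2\sqrt d .
\end{equation}
Moreover, all coordinates of a unit eigenvector exceed $\delta_2/4d$ in modulus. Otherwise we could replace a coordinate by zero and obtain a discarded vector after rescaling.

\smallskip\noindent{\it Step 2: condition numbers and gaps.}
Let $\lambda$ be an eigenvalue. By \eqref{second}, its unit right and left eigenvectors $v$ and $u$ are unique up to phase. Put $\omega(\lambda)=|u^*v|$.
Let $y$ be the image of $v$ under the Moore--Penrose inverse of $A-\lambda$. Then $y\perp v$, $\|y\|_2\le1/\delta_2$ and $(A-\lambda)y=v-uu^*v$.
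Testing on $v+\zeta y$, we get
\begin{equation}\label{pseudo}
 s_n(A-\lambda-\zeta)\le|\zeta|\,\omega(\lambda)+|\zeta|^2/\delta_2\qquad\text{for all }\zeta\in\C.
\end{equation}
If $v'$ is a unit eigenvector with eigenvalue $\lambda'\ne\lambda$, then $u^*v'=0$. By \eqref{second}, $v'$ is within $|\lambda-\lambda'|/\delta_2$ of $\C v$. Hence
\begin{equation}\label{gap}
 \omega(\lambda)\le2|\lambda-\lambda'|/\delta_2 .
\end{equation}

Suppose that $|\im\lambda|\le R_1$ and $\omega(\lambda)\le4R_1/\delta_2$. By \eqref{pseudo}, $s_n(A-x)\le12R_1^{1.9}$ on a real interval of length $2R_1$.
By \eqref{wegner}, the set of such $x\in[-3\sqrt d,3\sqrt d]$ has expected length at most $C_dnR_1^{1.88}$.
By Markov's inequality, this case occurs with probability at most $n^{-2}$, and we discard it.
Taking $\lambda'=\bar\lambda$ in \eqref{gap}, we see that every non-real eigenvalue now satisfies $|\im\lambda|>R_1$.

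Suppose next that $|\im\lambda|>R_1$ and $\omega(\lambda)\le R_2/\delta_2$. By \eqref{pseudo}, $s_n(A-z)\le R_2^{1.9}$ on a disc of radius $R_2$, on which $|\im z|\ge R_1/2$.
By \eqref{wegner}, the set of such $z$ with $|z|\le3\sqrt d$ has expected area at most $C_dnR_2^{3.78}$. This case also has probability at most $n^{-2}$, and we discard it.

Thus $\omega(\lambda)\ge R_2/\delta_2$ for every eigenvalue. In particular $u^*v\ne0$, which together with \eqref{second} shows that $\lambda$ is algebraically simple.
By \eqref{gap}, its distance to any other eigenvalue is at least $R_2/2$.

\smallskip\noindent{\it Step 3: distinct coordinates.}
Let $\delta=R_2^2$, and suppose that a unit eigenvector satisfies $|v_b-v_{b'}|\le\delta$ with $b\ne b'$. Normalize it. If $\lambda$ is real, then $v$ is now real.
Put $J=\{a,b,b'\}$ and $k=|J|$. Replace $v_b$ and $v_{b'}$ by a common value. If $k=2$, this value is $n^{-1/2}$. If $k=3$, it is the point of $\delta\Z[\ii]$ nearest to $v_b$.
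Replace $\lambda$ by the nearest point $z\in\delta\Z[\ii]$. The new vector has norm at most $2$ and satisfies $\|(A-z)v\|_2\le8d\delta$.

For real $\lambda$ there are at most $C_dn^3\delta^{-(k-1)}$ choices of $(J,\alpha,z)$, each of probability at most $(8d\delta)^{k-0.01}$.
For non-real $\lambda$ we have $|\im z|\ge R_1/2\ge(8d\delta)^{1/L^2}$, and there are at most $C_dn^3\delta^{-2(k-1)}$ choices, each of probability at most $(8d\delta)^{2k-0.01}$.
The total probability is at most $n^{-2}$.

\smallskip\noindent{\it Step 4: the uniform model.}
Suppose that $A$ avoids the events above and has the property described in Theorem~\ref{coste}. Then (i) and (iii) hold.
The eigenvalue $d$ has $\omega(d)=1$, because both of its eigenvectors are constant. The rows of $V^{-1}$ are the vectors $u^*/(u^*v)$, so
\[
 \|V\|\,\|V^{-1}\|\le n/\min_\lambda\omega(\lambda)\le n/R_2\le n^K .
\]
Diagonalizing $(A-z)^{-1}$ gives the rest of (ii).

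Let $\mathcal F_n\subset\Mc$ be the set of matrices which have the property described in Theorem~\ref{coste} but violate one of (i)--(iii).
Let $M'$ be a sum of $d$ independent uniform permutation matrices, and let $M_0$ be the sum of the first $d-s$ of them. If $M'\in\Mc$, then $M_0\in\mathcal M_{n,d-s}$.
Conditioning on $M_0$ and using Lemma~\ref{expand}, we obtain $\p\{M'\in\mathcal F_n\}\le o(1)+4n^{-2}$.
Theorems~\ref{contig} and \ref{coste} now complete the proof of Theorem~\ref{main}. \qed

\begin{rem}
Steps 1--3 hold for every fixed expander $M_0$, with failure probability at most $4n^{-2}$. Thus it is enough to choose one per cent of the edges at random
in order to make all eigenvalues in the disc $|\lambda|\le2\sqrt d$ simple and polynomially well conditioned.
\end{rem}

\end{document}
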